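\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\II}{\mathbf I}
\newcommand{\zu}{\zeta^{\mathfrak u}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\sv}{sv}
\DeclareMathOperator{\Li}{Li}

\numberwithin{equation}{section}

\begin{document}

\title[$p$-adic polylogarithms in subexponential time]
{Wolstenholme primes and $p$-adic polylogarithms in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For fixed $k$ we compute the Bernoulli number $B_{p-k}$ modulo $p$, and so
decide whether $p$ is a Wolstenholme prime, in expected time
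$\exp(O(\sqrt{\log p\log\log p}))$. The previous bound was $p^{1/2+o(1)}$.
The same running time is obtained for finite polylogarithms, multiple
harmonic sums, $p$-adic multiple zeta values, and Coleman iterated integrals
of bounded length on the thrice punctured line. All of these values also have
certificates that can be checked in time polynomial in $\log p$. The method
is an index calculus for mixed Tate motives. Its analysis uses the recently
obtained zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a large prime and $k$ a fixed positive integer. This paper gives a
subexponential algorithm for the finite polylogarithm
\[
\pounds_k(z)=\sum_{n=1}^{p-1}\frac{z^n}{n^k}\pmod p,
\]
for the Bernoulli number $B_{p-k}$ modulo $p$, and for the multiple harmonic
sums
\[
H_{p-1}(s_1,\dots,s_r)=\sum_{p>n_1>\dots>n_r>0}
\frac1{n_1^{s_1}\cdots n_r^{s_r}}
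\]
modulo a fixed power of $p$. The most familiar instance is the test for a
Wolstenholme prime. This is a prime with
$\binom{2p-1}{p-1}\equiv1\pmod{p^4}$, or equivalently with
$B_{p-3}\equiv0\pmod p$; see \cite{mcintosh}.

In weight one we have $\pounds_1(z)\equiv(1-z^p-(1-z)^p)/p$, which repeated
squaring evaluates in polynomial time. In higher weight the known methods are
exponential in $\log p$. The search for Wolstenholme primes by Booker, Hathi,
Mossinghoff and Trudgian \cite{bhmt} sums a number of terms proportional to
$p$. The baby-step giant-step method for recurrences \cite{chud,bgs} takes
time $p^{1/2+o(1)}$, and to our knowledge this is the best bound in the
literature for a single prime. The remainder trees of Costa, Gerbicz and
Harvey \cite{cgh} are fast on average, but only when all primes up to a bound
are treated together. For the related problem of factorials, Tal \cite{tal}
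has passed the square-root barrier with a quantum algorithm when $p-1$ has a
suitable divisor.

The sums above are governed by Coleman's $p$-adic iterated integrals
\cite{coleman}, and the algorithms for those integrals meet the same barrier.
The methods of Besser and de Jeu \cite{bdj} for polylogarithms, and of
Balakrishnan, Bradshaw and Kedlaya \cite{bbk} for hyperelliptic curves, are
at least linear in $p$. Best \cite{best} reduced the latter to
$p^{1/2+o(1)}$.

Our algorithm never computes a Frobenius operator. To evaluate the iterated
integrals at a point $z$, it collects rational numbers $x_i\equiv z\pmod p$
such that $x_i$ and $1-x_i$ have only small prime factors. The motivic
iterated integrals at these points lie in a vector space of small dimension.
We show that some combination $\sum c_i[x_i]$ with $\sum c_i=1$ annihilates
all of them up to length $k$. The $p$-adic integrals satisfy the same
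relation. Since the integrals from $z$ to $x_i$ are given by rapidly
convergent power series, the relation determines the values at $z$.

To state the results, let $w=e_{a_1}\cdots e_{a_n}$ be a word of length
$|w|=n$ in two letters $e_0,e_1$, and let
\[
I^p_w(z)=\int_0^z\frac{dt}{t-a_1}\cdots\frac{dt}{t-a_n}
\]
be the Coleman iterated integral based at the unit tangent vector at $0$.
The first form is integrated first, so $w=e_1e_0^{n-1}$ gives $-\Li_n(z)$,
where $\Li_n$ is the $p$-adic polylogarithm. The regularized values at $z=1$
are, up to sign, Furusho's $p$-adic multiple zeta values \cite{fur1}. To
compute $\alpha\in\Q_p$ modulo $p^N$ means to find a rational number in
$\alpha+p^N\Z_p$. Time is measured in bit operations, and
\[
L(p)=\exp\sqrt{\log p\,\log\log p}.
\]

\begin{theorem}\label{thm:main}
Fix $k$. There are a constant $C$ and a probabilistic algorithm with the
following property. Given a prime $p>C$, an integer $N\ge1$ and an integer
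$z\not\equiv0,1\pmod p$ with $|z|\le p^N$, it computes modulo $p^N$ all
$I_w^p(z)$ with $|w|\le k$, and all $p$-adic multiple zeta values of weight
at most $k$. The output is always correct, and the expected running time is
at most $(NL(p))^C$.
\end{theorem}

The second theorem returns to the finite sums.

\begin{theorem}\label{thm:finite}
Fix positive integers $k$, $N$ and $s_1,\dots,s_r$. For a large prime $p$,
each of the following can be computed, without error, in expected time
$L(p)^{O(1)}$:
\begin{enumerate}
\item[(a)] $\pounds_k(z)$ modulo $p$, for any given residue $z$;
\item[(b)] $H_{p-1}(s_1,\dots,s_r)$ modulo $p^N$;
\item[(c)] $B_{p-k}$ modulo $p$, if $k\ge3$ is odd.
\end{enumerate}
In particular, one can decide in this time whether $p$ is a Wolstenholme
prime.
\end{theorem}

If the points $x_i$ are supplied in advance, very few of them are needed.

\begin{theorem}\label{thm:cert}
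For each input in Theorems \ref{thm:main} and \ref{thm:finite} there is a
certificate of length $(\log p)^{O(1)}$ from which a deterministic procedure
obtains the output in time $(N\log p)^{O(1)}$. Given any other string, the
procedure either rejects it or returns a correct output. In particular, the
set of Wolstenholme primes belongs to $\mathrm{NP}\cap\mathrm{coNP}$.
\end{theorem}

The three theorems are proved in Section \ref{sec:eval}. One of the inputs is
very recent, so we isolate it:
\begin{equation}\label{eq:Z}
\text{no Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.}
\end{equation}
This is \cite[Theorem 1.1]{openai}; see also \cite{liu}. It enters only
through the estimate \eqref{eq:char}. Any zero-free half-plane
$\operatorname{Re}s>\theta$ with $\theta<1$ would do, and hence so would the
generalized Riemann hypothesis. The running times and the existence of
certificates depend on \eqref{eq:Z}. The correctness of the output does not.

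Several parts of the method have precedents. Collecting smooth relations
until they span is the index calculus of Adleman \cite{adleman}, analyzed
rigorously by Pomerance \cite{pom}. Finding motivic relations from the
coproduct, with one numerical evaluation for the primitive part, is Brown's
decomposition algorithm \cite{brown1}. Dan-Cohen and Wewers \cite{dcw} and
Corwin and Dan-Cohen \cite{cdc} apply such decompositions to solutions of the
$S$-unit equation. In that work a rational coefficient is recognized from an
approximation, and in Section \ref{sec:rel} we supply the denominator bound
that makes this step exact. Smooth solutions of ternary linear equations were
counted with the circle method by Balog and S\'ark\"ozy \cite{bs}, Lagarias
and Soundararajan \cite{ls}, and Harper \cite{harper}. We need more than a
count: the solutions in one residue class must not concentrate on a
hypersurface of low degree in their prime exponents. This is proved in
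Sections \ref{sec:primes} and \ref{sec:abc}.

The exponents in our bounds are large and grow with $k$. We make no claim
about practical running times, about Wilson quotients, or about $B_j$ modulo
$p$ for arbitrary $j$.

\section{Iterated integrals and their periods}\label{sec:periods}

In this section we recall the motivic iterated integrals and describe how
they depend on the endpoint. We follow Deligne and Goncharov \cite{dg} and
Goncharov \cite{gon}.

Let $S$ be a finite set of primes. Let $\XX_S$ be the set of rational numbers
$0<x<1$ such that $x$ and $1-x$ are $S$-units. As endpoints of paths, $0$ and
$1$ denote the unit tangent vectors pointing into the interval $(0,1)$. The
category of mixed Tate motives over $\Z[1/S]$ has de Rham Galois group
$\mathbb G_m\ltimes U$, with $U$ pro-unipotent. The ring
$\A=\bigoplus_{n\ge0}\A_n$ of functions on $U$ is a graded commutative Hopf
algebra, with $\A_0=\Q$ and each $\A_n$ of finite dimension. We call $n$ the
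weight.

For $x',x\in\XX_S\cup\{0,1\}$, the unipotent completion of the space spanned
by the paths from $x'$ to $x$ in $\mathbb P^1\setminus\{0,1,\infty\}$ is a
pro-object of this category. Its de Rham realization is
$\Q\langle\langle e_0,e_1\rangle\rangle$. Let $I(x';w;x)\in\A_{|w|}$ be the
function that sends $g\in U$ to the coefficient of $w$ in $g\cdot1$. Put
\[
I_w(x)=I(0;w;x),\qquad \zu(n)=-I(0;e_1e_0^{n-1};1).
\]
We use the following known facts.

\smallskip\noindent
(P1) We have $\A_1=\Z[1/S]^\times\otimes\Q$. For $x\in\XX_S$, the elements
$I_{e_0}(x)$ and $I_{e_1}(x)$ are the classes of $x$ and $1-x$, and
$I_{e_0}(1)=I_{e_1}(1)=0$. For $n\ge2$, the space of primitive elements of
$\A_n$ is $\Q\zu(n)$ if $n$ is odd and zero if $n$ is even \cite{dg}.

\smallskip\noindent
(P2) The empty word has integral $1$, and $I(x;w;x)=0$ for nonempty $w$.
Paths compose by $I(x'';w;x)=\sum_{w=w_1w_2}I(x'';w_1;x')I(x';w_2;x)$. If a
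word is written as its sequence of subscripts, then \cite{gon}
\begin{multline*}
\Delta I(a_0;a_1\dots a_n;a_{n+1})=
\sum_{0=i_0<\dots<i_{r+1}=n+1}I(a_0;a_{i_1}\dots a_{i_r};a_{n+1})\\
\otimes\prod_{j=0}^r I(a_{i_j};a_{i_j+1}\dots a_{i_{j+1}-1};a_{i_{j+1}}).
\end{multline*}

\smallskip\noindent
(P3) If $p\notin S$, there is a $\Q$-algebra homomorphism
$\per_p:\A\to\Q_p$ with $\per_pI_w(x)=I^p_w(x)$ \cite{cu,dcw,cdc}.

\smallskip\noindent
(P4) The single-valued period is a $\Q$-algebra homomorphism $\sv:\A\to\R$.
It satisfies $\sv\zu(n)=2\zeta(n)$ for odd $n\ge3$, and
$\sv I_w(x)=\LL_w(x)$ for $x\in\XX_S$, where $\LL_w$ is Brown's single-valued
multiple polylogarithm \cite{brown2,brown3}. On $(0,1)$, each $\LL_w$ is an
explicit polynomial in real multiple zeta values and the ordinary iterated
integrals from $0$ to $x$. In particular it is real analytic.
Coefficientwise,
\begin{equation}\label{eq:asymp}
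\sum_w\LL_w(x)\,w=\exp(2e_0\log x)+o(1)\qquad(x\to0^+).
\end{equation}
The numbers $\sv I_w(1)$ are explicit polynomials in real multiple zeta
values.

\smallskip
Now fix $k$ and put
\[
\II(x)=(I_w(x))_{|w|\le k}\in\mathcal V=\bigoplus_{|w|\le k}\A_{|w|}.
\]
Thus $\II(0)$ has the entry $1$ at the empty word and $0$ elsewhere. Write
$v(x)=(v_\ell(x))_{\ell\in S}$ for the vector of valuations of $x$, and
$\LL(x)=(\LL_w(x))_{1\le|w|\le k}$.

\begin{proposition}\label{prop:poly}
We have $\dim\A_n\le(|S|+n)^n$ for $n\ge1$. For every linear form
$\lambda:\mathcal V\to\Q$ there is a real polynomial $Q$ of degree at most
$k$ such that
\[
\lambda(\II(x))=Q\bigl(v(x),v(1-x),\LL(x)\bigr)\quad(x\in\XX_S),
\qquad \lambda(\II(0))=Q(0,0,0).
\]
\end{proposition}

\begin{proof}
The coproduct makes $\bigoplus_n\operatorname{Hom}(\A_n,\R)$ a graded
algebra. In degree $n\geq1$, the products of elements of positive degree span
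the annihilator of the primitive elements of $\A_n$. By (P1) and (P4), the
algebra is therefore generated by the valuations $v_\ell$ on $\A_1$ and the
restrictions of $\sv$ to $\A_3,\A_5,\dots$. This gives the dimension bound.

By (P2) there are homogeneous elements $c^w_{w_1,w_2}\in\A$, independent of
$x$, with
\[
\Delta I_w(x)=\sum_{w_1,w_2}I_{w_1}(x)\otimes c^w_{w_1,w_2}I_{w_2}(x)
\qquad(x\in\XX_S\cup\{0\}).
\]
If $\partial$ is one of the generators, then
$\partial(c^w_{w_1,w_2}I_{w_2}(x))$ is an affine function of
$(v(x),v(1-x),\LL(x))$, and its constant term is its value at $x=0$. By
induction, a product of $r$ generators takes $I_w(x)$ to a polynomial of
degree at most $r$ in these variables, again with constant term equal to the
value at $x=0$. A linear form on $\A_{|w|}$ is a combination of such products
with $r\le|w|$.
\end{proof}

\section{Linear relations}\label{sec:rel}

We next show that the linear relations among the vectors $\II(x)$ can be
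found exactly and quickly. The coproduct determines an element of $\A_n$ up
to a rational multiple of $\zu(n)$, and we bound the denominator of this
multiple by using the $\ell$-adic realizations.

Let $\ell$ be any prime, and fix a compatible system of roots of unity
$\zeta_{\ell^r}$. Let $\epsilon$ be the $\ell$-adic cyclotomic character of
$\operatorname{Gal}(\overline\Q/\Q)$. For odd $n\ge3$, the Soul\'e character
$\chi_{n,\ell}:\ker\epsilon\to\Z_\ell$ reduces modulo $\ell^r$ to the Kummer
character of
\begin{equation}\label{eq:soule}
\prod_{0<j<\ell^r,\ \ell\nmid j}(1-\zeta_{\ell^r}^j)^{j^{n-1}}.
\end{equation}
It satisfies
$\chi_{n,\ell}(\phi\sigma\phi^{-1})=\epsilon(\phi)^n\chi_{n,\ell}(\sigma)$.
We need two more of its properties.

\smallskip\noindent
(S1) Let $\gamma$ be the straight path from $0$ to $1$ and let
$\sigma\in\ker\epsilon$. Expand the pro-$\ell$ loop comparing $\sigma\gamma$
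with $\gamma$ by sending the standard generators to $\exp e_0$ and
$\exp e_1$. The coefficient of $e_1e_0^{n-1}$ is
$\pm\chi_{n,\ell}(\sigma)/((n-1)!\,(\ell^{n-1}-1))$ \cite{deligne,ihara}.

\smallskip\noindent
(S2) For fixed $n$, the character $\chi_{n,\ell}$ is nonzero for every $\ell$
and surjective for all large $\ell$.

\smallskip
For odd $\ell$, the nonvanishing in (S2) is a theorem of Soul\'e; see
\cite{is}. For $\ell=2$, the reduction modulo $4$ is the Kummer character of
$2$, and $2^{1/4}$ lies in no abelian field. As for surjectivity, when
$\ell>n$ the number \eqref{eq:soule} with $r=1$ generates the
$\epsilon^{1-n}$-component of the cyclotomic units of $\Q(\zeta_\ell)$ modulo
$\ell$th powers. The same component of the $\ell$-class group vanishes for
large $\ell$ \cite{soule}. The number is then not an $\ell$th power in
$\Q(\zeta_\ell)$, by \cite[Theorem 15.7]{wash}. Since $1-n$ is even, it does
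not become one in $\Q(\zeta_{\ell^\infty})$.

\begin{proposition}\label{prop:denom}
For each odd $n\ge3$ there is a positive integer $d_n$, independent of $S$,
with the following property. If $r\in\Q$ and $r\zu(n)$ is an integral linear
combination of products of elements $I(x';w;x)$, then $d_nr\in\Z$.
\end{proposition}

\begin{proof}
We may assume that every product has weight $n$. Fix a prime $\ell$. Identify
the $\ell$-adic realization with the de Rham realization tensored with
$\Q_\ell$, by an isomorphism of fibre functors that induces on the
weight-graded pieces the identification given by $(\zeta_{\ell^r})$. Such
isomorphisms exist because they form a torsor under a pro-unipotent group. We
obtain a homomorphism
$\varrho:\operatorname{Gal}(\overline\Q/\Q)\to(\mathbb G_m\ltimes U)(\Q_\ell)$.

Let $U^j\subset U(\Q_\ell)$ be the subgroup on which $\A_1,\dots,\A_{j-1}$
vanish. The quotient $U^j/U^{j+1}$ is a vector space, on which conjugation by
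$\varrho(\phi)$ is multiplication by $\epsilon(\phi)^j$. Choose an integer
$g>1$ that generates $(\Z/\ell)^\times$, and $\phi$ with $\epsilon(\phi)=g$.
Choose $\sigma_1\in\ker\epsilon$ such that $\chi_{n,\ell}(\sigma_1)$ has the
least possible valuation. Following a device of Sharifi \cite{sharifi}, put
\[
\sigma_{j+1}=\phi\sigma_j\phi^{-1}\sigma_j^{-g^j}.
\]
By induction $\varrho(\sigma_j)\in U^j$. Also
$\chi_{n,\ell}(\sigma_{j+1})=(g^n-g^j)\chi_{n,\ell}(\sigma_j)$.

We evaluate the given identity at $\varrho(\sigma_n)$. Products of two or
more factors of positive weight vanish there. Let $\gamma$ be a pro-$\ell$
path from $x'$ to $x$. Filter the completed $\Z_\ell$-module of such paths by
the powers of the augmentation ideal. This induces the weight filtration
after tensoring with $\Q_\ell$, and the $j$th graded piece is the free
$\Z_\ell$-module on the words of length $j$. Since
$\varrho(\sigma_n)\in U^n$, the element $\sigma_n\gamma-\gamma$ lies in the
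$n$th step of the filtration. Since $\gamma$ corresponds to a series with
constant term $1$, the class of this element in the $n$th graded piece is
\[
\sum_{|w|=n}I(x';w;x)(\varrho(\sigma_n))\,w.
\]
All these coefficients therefore lie in $\Z_\ell$. Hence
$r\beta_\ell\in\Z_\ell$, where by (S1)
\[
\beta_\ell=\zu(n)(\varrho(\sigma_n))
=\pm\frac{\chi_{n,\ell}(\sigma_1)}{(n-1)!\,(\ell^{n-1}-1)}
\prod_{j=1}^{n-1}(g^n-g^j).
\]
The number $\beta_\ell\in\Z_\ell$ does not depend on $S$. By (S2) it is
nonzero, and it is a unit for large $\ell$. We take
$d_n=\prod_\ell\ell^{v_\ell(\beta_\ell)}$.
\end{proof}

\begin{proposition}\label{prop:linalg}
Fix $k$. Given the list $S$ and points
$x_1,\dots,x_J\in\XX_S\cap[\frac14,\frac23]$, one can decide in deterministic
polynomial time whether
\begin{equation}\label{eq:relation}
\II(0)=\sum_{i=1}^Jc_i\,\II(x_i)
\end{equation}
has a solution with $c_i\in\Q$, and find one if it does.
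\end{proposition}

\begin{proof}
Let $\mathcal B_n$ be the list of all products of total weight $n$ of symbols
$I(x';w;x)$ with $w$ nonempty, $x'\in\{0,1\}$ and $x\in\{0,1,x_i\}$, where
$i$ is the same throughout each product. This list has $O(J)$ members. By
(P2), the reduced coproduct of a member is an explicit integral combination
of tensors from the lists $\mathcal B_j\otimes\mathcal B_{n-j}$ with $0<j<n$.
We find all linear relations in $\A_n$ among the members of $\mathcal B_n$,
by induction on $n\le k$.

For $n=1$ it suffices to factor $x_i$ and $1-x_i$ over $S$. For $n\ge2$, the
relations in lower weights give coordinates on the spans of the
$\mathcal B_j$. So we can write down the matrix of the reduced coproduct on
$\Q^{\mathcal B_n}$, and a basis of its kernel consisting of integer vectors.
If $n$ is even, this kernel is the space of relations, by (P1).

If $n$ is odd, each basis vector represents an element $r\zu(n)$ with
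$d_nr\in\Z$. Its single-valued period is $2r\zeta(n)$. By (P4), this period
can be computed to any number of digits in polynomial time. Indeed, the power
series for the real iterated integrals converge geometrically on
$[\frac14,\frac23]$, and multiple zeta values are obtained by composing paths
at $\frac12$. Rounding gives the integer $d_nr$. The space of relations is
the kernel of the resulting linear form $r$.

Each step is linear algebra over $\Q$ of polynomial size, and there are only
$k$ steps. Once the relations are known, \eqref{eq:relation} is an explicit
linear system.
\end{proof}

\section{Products of primes}\label{sec:primes}

From now on all constants depend only on $k$. We fix a large integer $A$, and
then assume that $p$ is large. Put
\[
X=p^A,\qquad R=p^{24},\qquad \delta=R^{-2},
\]
and let $y$ satisfy
\begin{equation}\label{eq:y}
(\log p)^A\le y\le L(p).
\end{equation}
The letter $Y$ stands for a quantity $y^C$, where the constant $C$ may change
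from one occurrence to the next. Thus $Y=p^{o(1)}$, and $Y$ absorbs any fixed
power of $\log p$. The largest absolute value of a coefficient of a
polynomial $P$ is denoted by $\|P\|$.

Put $M=\log X/\log y$ and $D=(4M)^M$. Then $M\to\infty$ and $4M\le\log p$, so
\begin{equation}\label{eq:D}
D\le p,\qquad\text{and}\qquad D\le Y\ \text{ if }\ y\ge L(p)/2.
\end{equation}

For $j=1,2,3$, let $\PP_j$ be the set of primes in $(y^j,y^{j+1}]$. Let
$\PP_j'$ be $\PP_j$ with its smallest and largest elements removed. Give
$\PP_j$ the probability measure $\pi_j(\ell)=1/(\kappa_j\ell)$, where
$\kappa_j=\log(1+1/j)+o(1)>1/4$. Write $t(n)=\log n/\log y$, and let $\mu_j$
be the mean of $t$ on $\PP_j$. Choose integers $m_j$ with
\begin{equation}\label{eq:m}
0\le m_j-\lfloor M/\mu_j\rfloor\le k.
\end{equation}
Then $M/5\le m_j-2k$ and $m_j\le M$. Let $n_j$ be the product of $m_j$
independent random primes with law $\pi_j$. A product of $r\le m_j$ such
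primes takes a given value $a$ with probability at most
\begin{equation}\label{eq:point}
r!\,4^r/a\le D/a.
\end{equation}

By \eqref{eq:Z}, for a character $\chi$ modulo $q$ we have
$L'/L(s,\chi)\ll\log(q(|\operatorname{Im}s|+2))$ in
$\operatorname{Re}s\ge0.88$, away from a possible pole at $1$. Perron's
formula then gives, for real $\tau$ and $u\ge2$,
\[
\sum_{\ell\le u}\chi(\ell)\ell^{i\tau}\log\ell
=\mathbf 1_{\chi=\chi_0}\frac{u^{1+i\tau}}{1+i\tau}
+O\bigl(u^{9/10}\log(q(|\tau|+2))\bigr).
\]
By partial summation and \eqref{eq:y}, it follows that for $q,|\tau|\le X$,
\begin{equation}\label{eq:char}
\Bigl|\sum_{\ell\in\PP_j}\pi_j(\ell)\chi(\ell)\ell^{i\tau}
-\frac{\mathbf 1_{\chi=\chi_0}}{\kappa_j}\int_j^{j+1}y^{i\tau t}\frac{dt}t
\Bigr|\le y^{-1/15}.
\end{equation}

For the rest of this section we fix $j$ and drop it from the notation, so
that $n=\ell_1\cdots\ell_m$. The exponents $v_\ell(n)$ have sum $m$, and
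fixing the size of $n$ imposes a second linear relation on them. We will show
that they satisfy no further relation of low degree, even approximately.

Fix a smooth function $h\ge0$ with support in $[-1,1]$ and integral $1$. Put
$h_\delta(u)=\delta^{-1}h(u/\delta)$ and
\[
\rho_r(T)=\E\,h_\delta\bigl(T-t(\ell_1\cdots\ell_r)\bigr).
\]

\begin{proposition}\label{prop:llt}
Let $m-2k\le r\le m$. For $0\le d\le3k$ we have
$\rho_r^{(d)}(T)\ll m^{-(d+1)/2}$, uniformly in $T$. If $T=M+O(1)$, then
$\rho_r(T)\gg m^{-1/2}$.
\end{proposition}

\begin{proof}
Let $\Lambda(\tau)=\E\exp(-i\tau t(\ell))$. Fourier inversion gives
\[
\rho_r^{(d)}(T)=\frac1{2\pi}\int(i\tau)^d\,\hat h(\delta\tau)\,
\Lambda(\tau)^r\exp(i\tau T)\,d\tau.
\]
By \eqref{eq:char}, the law of $t(\ell)$ tends to the law on $[j,j+1]$ with
density proportional to $1/t$. Its variance tends to some $\sigma^2>0$. Hence
$|\Lambda(\tau)|\le\exp(-c\tau^2)$ on any fixed bounded interval, with $c>0$
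depending on the interval. Also by \eqref{eq:char}, there is a constant $C_0$
such that $|\Lambda(\tau)|\le C_0/|\tau|+y^{-1/15}$ for $|\tau|\le X$. Since
$y^r\ge X^{1/5}$, we obtain
\[
|\Lambda(\tau)|^r\le(2C_0/|\tau|)^r+X^{-1/100}\qquad(|\tau|\le X).
\]
For $|\tau|>X$ we use the rapid decay of $\hat h$. The range $|\tau|\ge4C_0$
thus contributes $O(2^{-r}+\delta^{-d-1}X^{-1/100})$, which is negligible
when $A$ is large. The range $|\tau|\le4C_0$ contributes $O(m^{-(d+1)/2})$.

If $T=M+O(1)$, then $T=r\mu+O(1)$. Replace $\tau$ by $\tau/\sqrt r$ in the
bounded range. Dominated convergence gives
$\sqrt r\,\rho_r(T)\to(2\pi\sigma^2)^{-1/2}$.
\end{proof}

The next proof uses a variant of Hoeffding's decomposition of symmetric
statistics \cite{hoeffding}.

\begin{proposition}\label{prop:slice}
Let $T=M+O(1)$, and let $P$ be a real polynomial of degree at most $k$ in the
variables $v_\ell$ with $\ell\in\PP'$. Then
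\[
\|P\|\le Y\,\E\bigl[\,|P(v(n))|\,h_\delta(T-t(n))\bigr].
\]
\end{proposition}

\begin{proof}
For a function $\psi$ on $\PP^r$, define a polynomial on $\R^{\PP}$ by
\[
[\psi](v)=\sum_{q_1,\dots,q_r\in\PP}\psi(q_1,\dots,q_r)
\prod_{i=1}^r\bigl(v_{q_i}-\#\{i'<i:q_{i'}=q_i\}\bigr).
\]
It is unchanged when the arguments of $\psi$ are permuted. At $v=v(n)$ it
equals the sum of $\psi(\ell_{i_1},\dots,\ell_{i_r})$ over all $r$-tuples of
distinct indices. For a function $f$ on $\PP$, put
$\langle f,v\rangle=\sum_q f(q)v_q$. Summing over the last variable gives
\begin{equation}\label{eq:reduce}
[\psi\otimes f]=\langle f,v\rangle[\psi]
-\bigl[(f(q_1)+\dots+f(q_r))\,\psi\bigr].
\end{equation}

Call $\psi$ \emph{reduced} if it is symmetric and, in each variable,
orthogonal to $1$ and $t$ in $L^2(\pi)$. Let $\Pi$ be the orthogonal
projection onto the complement of $1$ and $t$. It has norm $O(1)$ on
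$L^\infty$, because $t$ is bounded and has variance $\gg1$.

A polynomial of degree $r$ has the same top-degree part as $[\psi]$ for some
symmetric $\psi$ on $\PP^r$. The function $\Pi^{\otimes r}\psi$ is reduced.
Up to permutations of the arguments, $\psi-\Pi^{\otimes r}\psi$ is a sum of
$O(1)$ functions $\psi'\otimes1$ and $\psi'\otimes t$ with
$\|\psi'\|_\infty\ll\|\psi\|_\infty$. By \eqref{eq:reduce} and descending
induction on the degree, we can therefore write
\[
P=P^*+(\langle1,v\rangle-m)P_1+(\langle t,v\rangle-T)P_2,
\qquad P^*=\sum_{r=0}^k[\psi_r],
\]
with each $\psi_r$ reduced and $\|P_2\|\le Y\|P\|$.

On the affine space $\langle1,v\rangle=m$, $\langle t,v\rangle=T$ we have
$P=P^*$. The variables indexed by $\PP'$ are free coordinates on this space,
and the other two are affine functions of them with coefficients at most $Y$.
Hence $\|P\|\le Y\max_r\|\psi_r\|_\infty$. Moreover
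$|P-P^*|\le Y\delta\|P\|$ at $v(n)$ whenever $h_\delta(T-t(n))\ne0$. Since
$Y\delta=o(1)$, it is enough to prove
\begin{equation}\label{eq:goal}
\max_r\|\psi_r\|_\infty\le Y\,\E\bigl[\,|P^*(v(n))|\,h_\delta(T-t(n))\bigr].
\end{equation}

Choose $s$ to maximize $m^{s/4}\|\psi_s\|_\infty$, and put
$\beta=\|\psi_s\|_\infty$. Then $\|\psi_r\|_\infty\le m^{(s-r)/4}\beta$ for
all $r$. Choose $q_1,\dots,q_s$ with $|\psi_s(q_1,\dots,q_s)|=\beta$. Let
$\nu_i$ be the point mass at $q_i$ minus $\pi$. This signed measure has total
mass zero, total variation at most $2$, and density at most $Y$ in absolute
value with respect to $\pi$. Put
\[
\mathcal J=\int P^*(v(n))\,h_\delta(T-t(n))\,
d\nu_1(\ell_1)\cdots d\nu_s(\ell_s)\,d\pi(\ell_{s+1})\cdots d\pi(\ell_m).
\]
Then $|\mathcal J|$ is at most the right side of \eqref{eq:goal}.

Expand $P^*(v(n))$ into terms $\psi_r(\ell_{i_1},\dots,\ell_{i_r})$. There
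are $O(m^{r-\omega})$ terms in which exactly $\omega$ of the indices are at
most $s$. In such a term, first integrate the variables of index greater than
$s$ that do not occur in $\psi_r$. This replaces $h_\delta$ by
$\rho_{m-s-r+\omega}$, evaluated at $T$ minus the sum of the remaining
$t(\ell_i)$.

There remain $r-\omega$ variables of index greater than $s$. In each of them
we may subtract from this function its linear Taylor polynomial in
$t(\ell_i)$, because $\psi_r$ is reduced. There are also $s-\omega$ variables
of index at most $s$ that do not occur in $\psi_r$. In each of them we may
subtract the constant term, because $\nu_i$ has mass zero. What is left is
bounded by a constant times the supremum of a derivative of order
$2(r-\omega)+(s-\omega)$. By Proposition \ref{prop:llt}, the terms with given
$r$ and $\omega$ contribute
\[
\ll m^{r-\omega}\cdot m^{(s-r)/4}\beta\cdot
m^{-1/2-(r-\omega)-(s-\omega)/2}
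=\beta\,m^{-1/2-(r-\omega)/4-(s-\omega)/4}.
\]
This is $O(\beta m^{-3/4})$ unless $r=\omega=s$. Since $\psi_s$ has mean zero
in each variable, the terms with $r=\omega=s$ contribute
\[
s!\,\psi_s(q_1,\dots,q_s)\,\rho_{m-s}(T)+O(\beta m^{-1}).
\]
Therefore $|\mathcal J|\gg\beta m^{-1/2}$, and \eqref{eq:goal} follows.
\end{proof}

\section{The equation $a+b=c$}\label{sec:abc}

Let $z\not\equiv0,1\pmod p$, and let $m_0$ be an integer with
$1\le m_0\le k+1$. Take $n_1,n_2,n_3$ to be independent, and put
\[
a=n_1,\qquad b=n_2,\qquad c=2^{m_0}n_3.
\]
These integers are pairwise coprime and prime to $p$. Let $\mathcal E$ be the
event
\[
a+b=c,\qquad(a,b,c)\equiv(z,1-z,1)\pmod p.
\]
We will compare $\mathcal E$ with the condition that $a+b-c$ is small. Write
$e(u)=\exp(2\pi iu)$, and put
\[
\hat K(\beta)=\max(0,1-|\beta|X/R),\qquad
K(u)=\int\hat K(\beta)e(\beta u)\,d\beta
=\frac RX\Bigl(\frac{\sin(\pi Ru/X)}{\pi Ru/X}\Bigr)^2.
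\]
Let $\mathfrak c_q$ be the Ramanujan sum, and define the functions of
$(a,b,c)$
\[
\mathfrak S(R')=\sum_{q\le R',\ p\nmid q}
\frac{\mathfrak c_q(a)\mathfrak c_q(b)\mathfrak c_q(c)}{\varphi(q)^2},
\qquad
\Sigma=\frac{\mathfrak S(R)+(p-1)\mathfrak S(R/p)}{(p-1)^3}.
\]
The summand is multiplicative and supported on squarefree $q$. At a prime
$\ell$ it equals $1/(\ell-1)$ if $\ell\mid abc$, and $-1/(\ell-1)^2$
otherwise. Since $c$ is even, the complete series is at least
$2\prod_{\ell>2}(1-(\ell-1)^{-2})>1.3$. The integer $abc$ has at most $3M$
odd prime factors, each greater than $y$. Inserting the factor
$(q/R')^{1/2}$ therefore shows that the tail is $O(R'^{-1/2})$. Consequently
\begin{equation}\label{eq:sigma}
\Sigma\ge p^{-2}\qquad\text{for every value of }(a,b,c).
\end{equation}

\begin{proposition}\label{prop:circle}
Let $P$ be a monomial of degree at most $2k$ in the valuations of
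$n_1,n_2,n_3$. Let $W$ be a smooth function supported in $[\frac12,5]^3$,
evaluated below at $(a,b,c)/X$. Then
\[
\E[PW\mathbf 1_{\mathcal E}]=\E[PW\,K(a+b-c)\,\Sigma]
+O\bigl(Y\|W\|_{C^{12}}\,p^{-3}X^{-1}\bigr).
\]
\end{proposition}

\begin{proof}
Each valuation is a sum of indicators that one of the random primes has a
given value. So $P$ is a sum of at most $Y$ indicators of events that fix at
most $2k$ of the primes. We condition on one such event and take $P=1$.
Writing $(x_1,x_2,x_3)=(a,b,c)$, each $x_j$ is now a fixed integer of size at
most $Y$ times a product of $r_j$ independent primes, with $M/5\le r_j\le M$.

Expand $W$ in a Fourier series of period $6$, and multiply by a fixed smooth
cutoff in each variable. This reduces us to $W=V_1\otimes V_2\otimes V_3$,
with $V_j$ supported in $[\frac14,6]$ and $\|V_j\|_{C^2}\le1$. Put
$(z_1,z_2,z_3)=(z,1-z,1)$,
$(\varepsilon_1,\varepsilon_2,\varepsilon_3)=(1,1,-1)$, and
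\[
Z_j(\alpha)=\E\bigl[\mathbf 1_{x_j\equiv z_j\,(p)}\,V_j(x_j/X)\,
e(\varepsilon_j\alpha x_j)\bigr].
\]
The left side of the proposition is $\int_0^1Z_1Z_2Z_3\,d\alpha$. On $\R/\Z$
let $\Psi(\alpha)=\sum\hat K(\alpha-s/q)$, summed over reduced fractions
$s/q$ with $q\le R$. The summands have disjoint supports.

We first insert the factor $\Psi$ in the integral. Given $\alpha$, choose a
reduced fraction with $q\le XR^{-1/2}$ and $|\alpha-s/q|\le R^{1/2}/(qX)$. If
$q\le R^{1/2}$, then $1-\Psi(\alpha)\le R^{-1/2}$. Otherwise write
$x_1=n'n''$, where $n'$ is the product of the first $\lfloor r_1/4\rfloor$
random primes. Then $X^{1/21}\le n'\le X^{1/2}$. Separate the congruence by
characters modulo $p$, separate $V_1$ by Mellin inversion, and split $n'$ and
$n''$ into dyadic ranges. By \eqref{eq:point} and Vinogradov's bilinear
estimate \cite[Chapter 13]{ik},
\[
Z_1(\alpha)\ll YD^2\bigl(q^{-1}+X^{-1/21}+q/X\bigr)^{1/2}\ll YD^2R^{-1/4}.
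\]
Parseval's identity and \eqref{eq:point} give $\int_0^1|Z_j|^2\ll YD/X$.
Inserting $\Psi$ therefore changes the integral by $O(YD^3R^{-1/4}X^{-1})$,
which is acceptable by \eqref{eq:D}.

Now let $\alpha=s/q+\beta$, with $q\le R$ and $|\beta|\le R/X$. Put
\[
f_j(x)=\mathbf 1_{x\equiv z_j\,(p)}\,e(\varepsilon_jsx/q),\qquad
g_j(x)=V_j(x/X)\,e(\varepsilon_j\beta x).
\]
Let $f_j^\flat(x)$ be the average of $f_j(ux)$ over $u\in(\Z/pq)^\times$. We
claim that
\begin{equation}\label{eq:major}
Z_j(\alpha)=\E[f_j^\flat(x_j)g_j(x_j)]+O(R^4X^{-1/200}).
\end{equation}
The primes dividing $pq$ have total $\pi_j$-mass at most $y^{-1/2}$. So the
probability that more than half of the $r_j$ random primes divide $pq$ is at
most $2^{r_j}y^{-r_j/4}\le X^{-1/25}$. Outside this event, condition on the
positions and values of those that divide $pq$. Then $x_j=dn'$, where $d$ is
fixed and $n'$ is a product of at least $r_j/2$ independent primes, each
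conditioned not to divide $pq$.

Expand $u\mapsto f_j(du)$ in characters of $(\Z/pq)^\times$. The coefficients
have modulus at most $1$, and the principal one is
$f_j^\flat(d)=f_j^\flat(x_j)$. For nonprincipal $\chi$ and $|\tau|\le X$,
\eqref{eq:char} gives
\[
|\E\,\chi(n')n'^{\,i\tau}|\le(2y^{-1/15})^{r_j/2}\le X^{-1/200}.
\]
The Mellin transform of $g_j$ on the imaginary axis is
$O(R^2(1+|\tau|)^{-2})$. Integrating over $\tau$ and summing over $\chi$
proves \eqref{eq:major}. The support of $\Psi$ has measure $O(R^3/X)$, so the
errors in \eqref{eq:major} are acceptable when $A$ is large.

It remains to identify the main term. Write $q=p^\nu q'$ with $p\nmid q'$,
and $s/q\equiv s'/q'+s''/p^\nu\pmod1$. Since $p\nmid x_j$,
\[
f_j^\flat(x_j)=\frac{\mathfrak c_{q'}(x_j)}{(p-1)\varphi(q')}\times
\begin{cases}
1&\nu=0,\\
e(\varepsilon_js''z_j/p)&\nu=1,\\
0&\nu\ge2.
\end{cases}
\]
As $z_1+z_2-z_3=0$, the sum of $f_1^\flat(a)f_2^\flat(b)f_3^\flat(c)$ over
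all the fractions $s/q$ modulo $1$ is $\Sigma$. The integral over $\beta$
produces $K(a+b-c)$.
\end{proof}

Let $\mathcal G$ be the real vector space spanned by the products of at most
$k$ of the functions
\[
\log\xi,\qquad\log\eta,\qquad\log(\eta-\xi),\qquad
\LL_w(\xi/\eta)\quad(|w|\le k)
\]
on the region $0<\xi<\eta$. It is a finite-dimensional space of real analytic
functions, and it depends only on $k$. Let $u$ be the vector of all
$v_\ell(n_j)$ with $\ell\in\PP_j'$ and $j=1,2,3$.

\begin{proposition}\label{prop:anti}
Let
\[
F=\sum_{|\alpha|\le k}f_\alpha(a/X,c/X)\,u^\alpha,
\]
where the $f_\alpha\in\mathcal G$ are not all zero. Then there are at least
$X^2/(p^2D^3Y)$ values of $(a,b,c)$ that satisfy $\mathcal E$ and
\[
X\le a\le2X,\qquad3X\le c\le4X,\qquad F\ne0.
\]
\end{proposition}

\begin{proof}
Let $\Omega=[\frac54,\frac74]\times[\frac{13}4,\frac{15}4]$. By analyticity,
the $L^2(\Omega)$ norm is a norm on $\mathcal G$. Scale $F$ so that the
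largest norm of an $f_\alpha$ is $1$. Since $\mathcal G$ is fixed, the
$f_\alpha$ and their derivatives up to order $12$ are then $O(1)$ on
$[1,2]\times[3,4]$. Fix a smooth $W$ with $0\le W\le1$, supported in
$[1,2]\times[\frac12,5]\times[3,4]$ and equal to $1$ near
$[\frac54,\frac74]\times[1,3]\times[\frac{13}4,\frac{15}4]$. On its support
$|F|\le Y$.

For $T=(T_1,T_2,T_3)$ put
\[
(\xi_1,\xi_2,\xi_3)=(y^{T_1},y^{T_2},2^{m_0}y^{T_3})/X,\qquad
h_T=\prod_{j=1}^3h_\delta(T_j-t(n_j)).
\]
Let $\mathcal T$ be the set of $T$ with $(\xi_1,\xi_3)\in\Omega$ and
$|\xi_1+\xi_2-\xi_3|\le1/(4R)$. On this set $T_j=M+O(1)$. Put
$P_T(u)=\sum f_\alpha(\xi_1,\xi_3)u^\alpha$. Apply Proposition
\ref{prop:slice} to the three groups of variables in turn, and then the
Cauchy--Schwarz inequality, noting that $\E h_T\ll1$. This gives
\[
\|P_T\|^2\le Y\,\E[P_T(u)^2h_T].
\]
If $T\in\mathcal T$ and $h_T\ne0$, then
$(a,b,c)/X=(\xi_1,\xi_2,\xi_3)+O(\delta\log y)$. In that case $W=1$,
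$K(a+b-c)\gg R/X$ and $F=P_T(u)+O(Y\delta)$. Since $K\ge0$ and
$\int_{\mathcal T}h_T\,dT\le1$, we get
\[
\E[F^2W\,K(a+b-c)]\gg\frac RX\int_{\mathcal T}
\bigl(Y^{-1}\|P_T\|^2-Y\delta\bigr)\,dT\ge\frac1{YX}.
\]
In the last step we used that $dT\asymp(\log y)^{-3}d\xi_1d\xi_2d\xi_3$, and
that $\xi_2$ runs over an interval of length $1/(2R)$ for each
$(\xi_1,\xi_3)\in\Omega$.

The function $F^2W$ is a sum of at most $Y$ terms to which Proposition
\ref{prop:circle} applies. With \eqref{eq:sigma}, this yields
\[
\E[F^2W\mathbf 1_{\mathcal E}]\ge\frac1{Yp^2X}.
\]
Finally $F^2W\le Y$, and by \eqref{eq:point} each value of $(a,b,c)$ with
$W\ne0$ has probability $O(D^3X^{-3})$.
\end{proof}

\section{Evaluation of the integrals}\label{sec:eval}

We now prove the theorems of the introduction. We first show that the
relation \eqref{eq:relation} exists and can be found by random sampling, and
then use it to evaluate the $p$-adic integrals.

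Let $S$ be the set of primes up to $y^4$. Then $p\notin S$, and
$\dim\mathcal V\le Y$ by Proposition \ref{prop:poly}. Call a pair of integers
$(a,c)$ a \emph{candidate} if
\[
X\le a\le2X,\qquad3X\le c\le4X,\qquad a\equiv z,\quad c\equiv1\pmod p.
\]
Call it \emph{smooth} if, in addition, every prime factor of $ac(c-a)$ lies
in $S$. In that case $a/c$ belongs to $\XX_S\cap[\frac14,\frac23]$ and to
$z+p\Z_p$.

\begin{proposition}\label{prop:span}
Let $\mathcal W\subset\mathcal V$ be a subspace that does not contain
$\II(0)$. With probability at least $1/(D^3Y)$, a uniformly random candidate
$(a,c)$ is smooth and satisfies $\II(a/c)\notin\mathcal W$.
\end{proposition}

\begin{proof}
Choose a linear form $\lambda$ that vanishes on $\mathcal W$ but not at
$\II(0)$, and let $Q$ be the polynomial of Proposition \ref{prop:poly}.

For the moment regard $m_0,\dots,m_3$ and $u$ as real variables, and let
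$0<\xi<\eta$. For $j=1,2,3$ there is a unique vector
$\mathbf v_j\in\R^{\PP_j}\subset\R^S$ that agrees with $u$ on $\PP_j'$, has
coordinate sum $m_j$, and for which $\sum_\ell\mathbf v_{j,\ell}\log\ell$
equals
\[
\log(\xi X),\qquad\log((\eta-\xi)X),\qquad\log(\eta X)-m_0\log2,
\]
respectively. Put
\[
\mathcal F=Q\bigl(\mathbf v_1-\mathbf v_3-m_0v(2),\
\mathbf v_2-\mathbf v_3-m_0v(2),\ \LL(\xi/\eta)\bigr).
\]
This is a polynomial of degree at most $k$ in $m_0,\dots,m_3$ and $u$, with
coefficients in $\mathcal G$.

We claim that $\mathcal F$ is not identically zero. Fix $\ell\in\PP_1$ and
$\ell'\in\PP_2$. For $0<x<1$, take $\xi=x/X$, $\eta=1/X$ and $m_0=0$, and
choose the other variables so that
\[
\mathbf v_1=\frac{\log x}{\log\ell}\,v(\ell),\qquad
\mathbf v_2=\frac{\log(1-x)}{\log\ell'}\,v(\ell'),\qquad\mathbf v_3=0.
\]
Let $x\to0$. By \eqref{eq:asymp}, and since the error there is a power of $x$
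times a bounded quantity by (P4), $\mathcal F$ differs by $o(1)$ from a
polynomial in $\log x$. The constant term of this polynomial is
$Q(0,0,0)=\lambda(\II(0))\ne0$. A nonzero polynomial in $\log x$ does not
tend to zero, and the claim follows.

A nonzero polynomial of degree at most $k$ cannot vanish on a grid with $k+1$
points on each side. So we can fix integers $1\le m_0\le k+1$ and
$m_1,m_2,m_3$ as in \eqref{eq:m} for which $\mathcal F$ remains nonzero.
Setting $(\xi,\eta)=(a/X,c/X)$ then gives a function $F$ as in Proposition
\ref{prop:anti}. When $a+b=c$ we have $\mathbf v_j=v(n_j)$, and hence
$F=\lambda(\II(a/c))$. The triples counted in Proposition \ref{prop:anti}
thus give distinct smooth candidates with $\II(a/c)\notin\mathcal W$. There
are $O(X^2/p^2)$ candidates in all.
\end{proof}

Let $G(z)=\sum_{|w|\le k}I_w^p(z)\,w$. We regard it as an element of
$\Q_p\langle e_0,e_1\rangle$ modulo the words of length greater than $k$.

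\begin{proposition}\label{prop:eval}
Suppose that \eqref{eq:relation} holds, with all $x_i\in z+p\Z_p$. Then
$G(z)$ can be computed modulo $p^N$ in deterministic time polynomial in $N$,
$\log p$ and the total bit length of $z$, the $x_i$ and the $c_i$.
\end{proposition}

\begin{proof}
For $x\in z+p\Z_p$ we have $G(x)=G(z)G(z,x)$, where $G(z,x)$ is the power
series in $x-z$ determined by
\[
\frac{d}{dx}G(z,x)=G(z,x)\Bigl(\frac{e_0}x+\frac{e_1}{x-1}\Bigr),
\qquad G(z,z)=1.
\]
Since $z$ and $z-1$ are $p$-adic units, the term of degree $j\ge1$ has
valuation at least $j-k\log j/\log p\ge j/2$. So $G(z,x)$ is $p$-integral,
and it can be computed modulo $p^{N'}$ from the terms of degree at most
$2N'$.

Apply $\per_p$ to \eqref{eq:relation}. By (P3) we get $\sum c_iG(x_i)=1$,
that is,
\[
G(z)\,\Theta=1,\qquad\Theta=\sum_ic_i\,G(z,x_i).
\]
The coefficient of the empty word in $\Theta$ is $\sum c_i=1$. Therefore
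\[
G(z)=\sum_{j=0}^k(1-\Theta)^j.
\]
Choose $d\ge0$ with $v_p(c_i)\ge-d$ for all $i$; the bit length of the $c_i$
is such a number. It is then enough to know each $G(z,x_i)$ modulo
$p^{N+kd}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take an integer $y$ between $L(p)/2$ and $L(p)$, so that $D\le Y$ by
\eqref{eq:D}. Draw independent random candidates, and test each for
smoothness by trial division. Consider the span of the vectors $\II(a/c)$
from the smooth candidates found so far. As long as it does not contain
$\II(0)$, the next draw enlarges it with probability at least $1/Y$, by
Proposition \ref{prop:span}. Since $\dim\mathcal V\le Y$, the expected number
of draws before it contains $\II(0)$ is at most $y^{C_1}$, for a constant
$C_1$.

The algorithm draws $2y^{C_1}$ candidates and applies Proposition
\ref{prop:linalg} to the smooth ones. By Markov's inequality it finds a
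relation \eqref{eq:relation} with probability at least $\frac12$. If it
fails, it starts again. Each attempt takes time $L(p)^{O(1)}$. Proposition
\ref{prop:eval} then gives $G(z)$ modulo $p^N$ in time $(NL(p))^{O(1)}$.

Let $\Phi$ be the generating series of the integrals from $0$ to $1$, and let
$\iota$ exchange $e_0$ and $e_1$. Composition of paths and the substitution
$t\mapsto1-t$ give $G(z)=\Phi\cdot\iota G(1-z)$; see \cite{fur1}. Thus
\[
\Phi=G(2)\,\bigl(\iota G(-1)\bigr)^{-1},
\]
and two more runs of the algorithm give the $p$-adic multiple zeta values.
The coefficients of $G(2)$ and $G(-1)$ have valuation at least $-kd$, with
$d$ as in the last proof, so the extra precision needed is within the stated
bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
(a) For $z\equiv0,1$ and $p>k+1$ we have $\pounds_k(z)\equiv0$. For the other
residues, Besser \cite{besser} records the congruence
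\[
\pounds_k(z)\equiv(1-z^p)\bigl(\Li_k(z)-p^{-k}\Li_k(z^p)\bigr)\pmod p.
\]
We compute $G(z)$ by Theorem \ref{thm:main}. Since $z^p\equiv z$, we then
obtain $G(z^p)=G(z)G(z,z^p)$, with $z^p$ reduced modulo the working power of
$p$.

(b) Let $\zeta_p(\mathbf s)$ denote Deligne's $p$-adic multiple zeta value of
index $\mathbf s$, divided by $p^{|\mathbf s|}$, where $|\mathbf s|$ is the
weight. By \cite[Theorem 2.8]{fur2}, it is a fixed polynomial in $1/p$ and
the coefficients of $\Phi$ of weight at most $|\mathbf s|$. A theorem of
Jarossay, in the form given in \cite[\S2.1]{rosen}, states that
\begin{multline*}
H_{p-1}(s_1,\dots,s_r)=\sum_{i=0}^r(-1)^{s_1+\dots+s_i}
\sum_{l_1,\dots,l_i\ge0}\ \prod_{j=1}^i\binom{s_j+l_j-1}{l_j}p^{l_j}\\
\times\zeta_p(s_i+l_i,\dots,s_1+l_1)\,\zeta_p(s_{i+1},\dots,s_r).
\end{multline*}
The same reference records Yasuda's bound
$\zeta_p(\mathbf s)\in\sum_{l\ge0}\frac{p^l}{(|\mathbf s|+l)!}\Z_p$. For
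large $p$, it shows that the terms with $l_1+\dots+l_i\ge N$ vanish modulo
$p^N$. The remaining terms are fixed in number and have bounded weight, so
Theorem \ref{thm:main} applies.

(c) This follows from (b) and Glaisher's congruence
\[
H_{p-1}(k-1)\equiv\frac{k-1}k\,p\,B_{p-k}\pmod{p^2},
\]
which holds for odd $k\ge3$ and $p>k+1$; see \cite{mestrovic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cert}]
Now take an integer $y$ between $(\log p)^A$ and $2(\log p)^A$, so that
$Y=(\log p)^{O(1)}$. The vectors $\II(a/c)$ from all smooth candidates span a
space that contains $\II(0)$. Otherwise Proposition \ref{prop:span} would
produce a smooth candidate outside this space. Hence some set of at most
$\dim\mathcal V\le Y$ smooth candidates admits a relation
\eqref{eq:relation}.

The certificate lists such a set for each of the residues needed, namely $z$,
$2$ and $-1$. Each candidate has $O(\log p)$ digits. The procedure checks
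that the listed pairs are smooth candidates, and looks for a relation by
Proposition \ref{prop:linalg}. It rejects if either step fails. Otherwise it
applies Proposition \ref{prop:eval} and the formulas in the last two proofs.
Every step is deterministic and takes time $(N\log p)^{O(1)}$. The relation
is established exactly, so any list that is accepted gives a correct output.

Primality can be tested in polynomial time \cite{aks}. A certificate for
$B_{p-3}$ modulo $p$ therefore proves either that $p$ is a Wolstenholme prime
or that it is not.
\end{proof}

\begin{thebibliography}{BHMT22}

\bibitem[Adl79]{adleman} L. Adleman, A subexponential algorithm for the
discrete logarithm problem with applications to cryptography, \emph{Proc.
20th IEEE Symposium on Foundations of Computer Science}, 1979.

\bibitem[AKS04]{aks} M. Agrawal, N. Kayal and N. Saxena, PRIMES is in P,
\emph{Ann. of Math.} 160 (2004).

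\bibitem[BBK10]{bbk} J. Balakrishnan, R. Bradshaw and K. Kedlaya, Explicit
Coleman integration for hyperelliptic curves, arXiv:1004.4936.

\bibitem[BS84]{bs} A. Balog and A. S\'ark\"ozy, On sums of integers having
small prime factors I, II, \emph{Studia Sci. Math. Hungar.} 19 (1984).

\bibitem[Bes02]{besser} A. Besser, Finite and $p$-adic polylogarithms,
\emph{Compositio Math.} 130 (2002).

\bibitem[BdJ08]{bdj} A. Besser and R. de Jeu, $\mathrm{Li}^{(p)}$-service? An
algorithm for computing $p$-adic polylogarithms, \emph{Math. Comp.} 77
(2008).

\bibitem[Bes18]{best} A. J. Best, Explicit Coleman integration in larger
characteristic, arXiv:1806.03393.

\bibitem[BHMT22]{bhmt} A. Booker, S. Hathi, M. Mossinghoff and T. Trudgian,
Wolstenholme and Vandiver primes, \emph{Ramanujan J.} 58 (2022).

\bibitem[BGS07]{bgs} A. Bostan, P. Gaudry and \'E. Schost, Linear recurrences
with polynomial coefficients and application to integer factorization and
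Cartier--Manin operator, \emph{SIAM J. Comput.} 36 (2007).

\bibitem[Bro12]{brown1} F. Brown, On the decomposition of motivic multiple
zeta values, \emph{Adv. Stud. Pure Math.} 63 (2012).

\bibitem[Bro14]{brown2} F. Brown, Single-valued motivic periods and multiple
zeta values, \emph{Forum Math. Sigma} 2 (2014).

\bibitem[Bro17]{brown3} F. Brown, Notes on motivic periods, \emph{Commun.
Number Theory Phys.} 11 (2017).

\bibitem[C\"U13]{cu} A. Chatzistamatiou and S. \"Unver, On $p$-adic periods
for mixed Tate motives over a number field, \emph{Math. Res. Lett.} 20
(2013).

\bibitem[CC88]{chud} D. V. Chudnovsky and G. V. Chudnovsky, Approximations
and complex multiplication according to Ramanujan, in \emph{Ramanujan
Revisited}, Academic Press, 1988.

\bibitem[Col82]{coleman} R. Coleman, Dilogarithms, regulators and $p$-adic
$L$-functions, \emph{Invent. Math.} 69 (1982).

\bibitem[CDC18]{cdc} D. Corwin and I. Dan-Cohen, The polylog quotient and the
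Goncharov quotient in computational Chabauty--Kim theory I, arXiv:1812.05707.

\bibitem[CGH14]{cgh} E. Costa, R. Gerbicz and D. Harvey, A search for Wilson
primes, \emph{Math. Comp.} 83 (2014).

\bibitem[DCW16]{dcw} I. Dan-Cohen and S. Wewers, Mixed Tate motives and the
unit equation, \emph{Int. Math. Res. Not.} (2016).

\bibitem[Del89]{deligne} P. Deligne, Le groupe fondamental de la droite
projective moins trois points, in \emph{Galois Groups over $\Q$}, Springer,
1989.

\bibitem[DG05]{dg} P. Deligne and A. Goncharov, Groupes fondamentaux
motiviques de Tate mixte, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).

\bibitem[Fur04]{fur1} H. Furusho, $p$-adic multiple zeta values I,
\emph{Invent. Math.} 155 (2004).

\bibitem[Fur07]{fur2} H. Furusho, $p$-adic multiple zeta values II,
\emph{Amer. J. Math.} 129 (2007).

\bibitem[Gon05]{gon} A. Goncharov, Galois symmetries of fundamental groupoids
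and noncommutative geometry, \emph{Duke Math. J.} 128 (2005).

\bibitem[Har16]{harper} A. J. Harper, Minor arcs, mean values, and
restriction theory for exponential sums over smooth numbers, \emph{Compositio
Math.} 152 (2016).

\bibitem[Hoe48]{hoeffding} W. Hoeffding, A class of statistics with
asymptotically normal distribution, \emph{Ann. Math. Statist.} 19 (1948).

\bibitem[IS87]{is} H. Ichimura and K. Sakaguchi, The non-vanishing of a
certain Kummer character $\chi_m$ (after C. Soul\'e), and some related
topics, \emph{Adv. Stud. Pure Math.} 12 (1987).

\bibitem[Iha91]{ihara} Y. Ihara, Braids, Galois groups, and some arithmetic
functions, \emph{Proc. ICM Kyoto 1990}, Springer, 1991.

\bibitem[IK04]{ik} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory},
Amer. Math. Soc., 2004.

\bibitem[LS12]{ls} J. Lagarias and K. Soundararajan, Counting smooth
solutions to the equation $A+B=C$, \emph{Proc. London Math. Soc.} 104 (2012).

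\bibitem[Liu26]{liu} B. Liu, Improved zero-free half-planes for the
quasi-Riemann hypothesis, arXiv:2610.12234.

\bibitem[McI95]{mcintosh} R. J. McIntosh, On the converse of Wolstenholme's
theorem, \emph{Acta Arith.} 71 (1995).

\bibitem[Me\v s11]{mestrovic} R. Me\v strovi\'c, Wolstenholme's theorem: its
generalizations and extensions in the last hundred and fifty years
(1862--2012), arXiv:1111.3057.

\bibitem[Ope26]{openai} OpenAI, The quasi-Riemann hypothesis: a zero-free
half-plane $\Re s>7/8$, preprint, 30 September 2026,
\texttt{github.com/openai/math}.

\bibitem[Pom87]{pom} C. Pomerance, Fast, rigorous factorization and discrete
logarithm algorithms, in \emph{Discrete Algorithms and Complexity}, Academic
Press, 1987.

\bibitem[Ros17]{rosen} J. Rosen, The completed finite period map and Galois
theory of supercongruences, arXiv:1703.04248.

\bibitem[Sha02]{sharifi} R. Sharifi, Relationships between conjectures on the
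structure of pro-$p$ Galois groups unramified outside $p$, \emph{Proc.
Sympos. Pure Math.} 70 (2002).

\bibitem[Sou99]{soule} C. Soul\'e, Perfect forms and the Vandiver conjecture,
\emph{J. Reine Angew. Math.} 517 (1999).

\bibitem[Tal26]{tal} Y. Tal, Quantum algorithms for modular factorials,
arXiv:2607.29453.

\bibitem[Was97]{wash} L. Washington, \emph{Introduction to Cyclotomic
Fields}, second edition, Springer, 1997.

\end{thebibliography}

\end{document}
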